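\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Stochastic Cahn--Hilliard equation as the critical limit\\ of the three-dimensional Kawasaki--Kac model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{R\'esum\'e}
On \'etudie un alliage binaire sur un r\'eseau de dimension trois, avec interaction de Kac et dynamique de Kawasaki. On montre que ses fluctuations d'\'equilibre dans la fen\^etre critique convergent vers la solution de l'\'equation de Cahn--Hilliard stochastique renormalis\'ee. La preuve encadre la forme de Dirichlet du syst\`eme de spins entre celles de deux diffusions qui ont la m\^eme limite.

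\section*{Abstract}
We study a binary alloy on a three-dimensional lattice, with Kac interaction and Kawasaki exchange dynamics. We prove that, throughout the critical window, its equilibrium fluctuations converge to the solution of the renormalized stochastic Cahn--Hilliard equation with conservative white noise, that is, to the conservative $\Phi^4_3$ dynamics. The limit does not depend on the choice of the exchange rates. The result extends to initial laws with uniformly integrable densities. The proof places the Dirichlet form of the spin system between the forms of two diffusions which have the same limit.

\section*{Introduction and main results}

The concentration $u\in[-1,1]$ of a binary alloy subject to thermal fluctuations is usually described by the Cahn--Hilliard--Cook equation \cite{CH,Cook}
\begin{equation}\label{CHC}
\partial_tu=-\Delta\big(\Delta u-\psi(u)\big)+\sqrt2\,\nabla\cdot\vec\xi,\qquad
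\psi(u)=\frac12\ln\frac{1+u}{1-u}-\beta u ,
\end{equation}
where $\vec\xi$ is a space-time white noise. Debussche and Gouden\`ege \cite{DG}, building on \cite{DZ}, solved this equation in dimension one by adding two reflection measures. They also showed that the solution is a limit of polynomial models. Two questions remain behind their work. Alloys are three-dimensional, and there the noise is too rough for $\psi(u)$ to make sense. Moreover \eqref{CHC} is phenomenological, and one would like to know which stochastic equation, if any, describes a system of atoms.

The standard microscopic model is the Ising model with a Kac interaction of range $\gamma^{-1}$, in which neighbouring spins are exchanged (Kawasaki dynamics). Its mean-field free energy is the logarithmic potential of \eqref{CHC}, and its hydrodynamic limit is a nonlocal deterministic equation \cite{GL}. Noise and nonlinearity can survive together near the critical point. Giacomin, Lebowitz and Presutti \cite{GLP} conjectured that the critical fluctuations of Kac models obey nonlinear stochastic equations, of Cahn--Hilliard type when the dynamics is conservative.

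For the non-conservative Glauber dynamics this has been proved in dimension one \cite{BPRS,FR}, two \cite{MW1} and three \cite{GMW}. For the Kawasaki dynamics, dimension one is studied by Iberti \cite{Ib} and by Zhang \cite{Zh}, and Wu \cite{Wu} treats a continuum analogue. The two-dimensional limit equation is solved in \cite{RYZ}. We know of no result for the conservative particle system in dimension three.

In this article we prove the three-dimensional conservative case at equilibrium. On a torus of $\gamma^{-4}$ sites per side, at times of order $\gamma^{-14}$, the local magnetization divided by $\gamma^3$ converges to the solution of
\begin{equation}\label{SCH}
\partial_tX=-\Delta\Big(\Delta X-\frac13X^3+(\infty+A)X\Big)+\sqrt2\,\nabla\cdot\vec\xi
\end{equation}
(Theorem \ref{Th:main}). This is Model B of \cite{HH}. The infinite constant is an explicit shift of the temperature, and $A\in\R$ is arbitrary. Thus, in the physical dimension and near the critical point, the alloy is described by the renormalized polynomial model. Theorem \ref{Th:noneq} extends the result to initial laws with uniformly integrable densities. We do not treat deterministic initial configurations, nor an exactly prescribed number of particles, and we assume that the interaction is positive definite.

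Two difficulties meet here. The microscopic current is not a function of the local magnetization, so the evolution equation is not closed. And the limit equation is so singular that small errors in the current cannot simply be discarded. We avoid writing an equation for the spins. As in \cite{DG,ASZ}, we rely on reversibility, and we use the variational description of resolvents \cite{Mo}, for which a small \emph{relative} error on the Dirichlet form is harmless. The Hubbard--Stratonovich transformation (used for functional inequalities in \cite{BB}) couples the spins to a smooth field. We show that the Kawasaki form lies asymptotically between the forms of two diffusions for this field. One has the mobility $-\Delta$, and the other has a mobility damped at high frequencies. The lower bound uses the transience of $\Z^3$, in the spirit of \cite{LY}.

It then remains to prove that both diffusions converge to \eqref{SCH}. We adapt the paracontrolled analysis of \cite{GIP,CC,MW2,MWX} so that it is uniform in the mobility. Higher powers of the field disappear as in \cite{HX,FG}. The bounds that we need on the Gibbs measure come from a continuity argument in the temperature, in the tradition of \cite{BFS}, and its limit is identified through a dynamics, as in \cite{HI}.

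\section{Preliminaries}\label{S1}

Let $\T=(\R/\Z)^3$. Frequencies belong to $2\pi\Z^3$ and $\jp p=(1+|p|^2)^{1/2}$. We identify a function of $p$ with the Fourier multiplier that it defines. We denote by $(\Delta_j)_{j\ge-1}$ the Littlewood--Paley blocks and by $\cC^\alpha$ the closure of the smooth functions for $\|f\|_\alpha=\sup_j2^{j\alpha}\|\Delta_jf\|_\infty$. In Bony's decomposition $fg=f\prec g+f\circ g+g\prec f$, with $f\circ g=\sum_{|i-j|\le1}\Delta_if\Delta_jg$, we have \cite{GIP}
\begin{gather*}
\|f\prec g\|_{\alpha'}\lesssim\|f\|_\infty\|g\|_{\alpha'},\qquad
\|f\prec g\|_{\alpha+\alpha'}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\quad(\alpha<0),\\
\|f\circ g\|_{\alpha+\alpha'}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\quad(\alpha+\alpha'>0),\qquad
\|(f\prec g)\circ h-f(g\circ h)\|_{\alpha+\alpha'+\alpha''}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\|h\|_{\alpha''},
\end{gather*}
the last one for $0<\alpha<1$ and $\alpha'+\alpha''<0<\alpha+\alpha'+\alpha''$. We fix
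\[
\kappa=0.001,\qquad s=0.502,\qquad \eta=0.51 .
\]

We first describe the lattice model. For $N\ge1$ let $\T_N=(N^{-1}\Z/\Z)^3$ and
\[
\gamma=N^{-1/4},\qquad\delta=\gamma^3,\qquad\Theta=N^2\delta^{-2}=\gamma^{-14},\qquad\text{so that }N^3\delta^4=1 .
\]
Let $K\in C_c^\infty(\R^3)$ be even, with
\[
K\ge0,\qquad\hat K\ge0,\qquad\int K=1,\qquad\int x_ix_jK(x)\,dx=2\cdot\mathbf 1_{i=j}.
\]
Let $K_\delta$ be the periodization of $\delta^{-3}K(\cdot/\delta)$. Its range is of order $\gamma^{-1}$ lattice steps. For $\sigma\in\{-1,1\}^{\T_N}$ the Gibbs measure and the rescaled magnetization are
\[
\mu_N(\sigma)\propto\exp\Big(\frac\beta{2N^3}\sum_{x,y}K_\delta(x-y)\sigma_x\sigma_y\Big),\qquad
\Xi(\sigma)=\frac1{\delta N^3}\sum_y\sigma_yK_\delta(\cdot-y).
\]
For a nearest-neighbour edge $e=\{x,y\}$, let $\sigma^e$ be $\sigma$ with $\sigma_x$ and $\sigma_y$ exchanged, and $\nabla_ef=f(\sigma^e)-f(\sigma)$. The Kawasaki dynamics $(\sigma(t))_{t\ge0}$ has generator and Dirichlet form
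\[
Lf=\Theta\sum_ec_e\nabla_ef,\qquad\cE(f)=\frac\Theta2\sum_e\mu_N\big(c_e(\nabla_ef)^2\big).
\]
We assume that $c_e(\sigma)\mu_N(\sigma)=c_e(\sigma^e)\mu_N(\sigma^e)$ and that $\sup_{e,\sigma}|c_e(\sigma)-1|\to0$. An exchange changes the energy by $O(\gamma)$, so this covers the Metropolis rates and the heat-bath rates $2\mu_N(\sigma^e)/(\mu_N(\sigma)+\mu_N(\sigma^e))$.

We now describe the regularizations of the limit equation.

\begin{Def}
A \emph{scheme} is a triple $(a,r,\rho)$ of even functions of $p$. The mobility $a$ is either $1$ or
\[
a_M(p)=|p|^2\big(1+|p|^2/M^2\big)^{-1.05},\qquad M\in[1,\infty].
\]
The function $r$ satisfies $|\nabla^kr|\lesssim_k\jp p^{-k}$ on $\R^3$, $\rho$ is bounded and rapidly decreasing, and $r(0)=\rho(0)=1$. A sequence of schemes is \emph{convergent} if the bounds on $r$ and $\sup|\rho|$ are uniform, $r,\rho\to1$ pointwise, and either $a=1$ throughout or $M\to\infty$. Its limiting mobility is then $1$ or $|p|^2$.
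\end{Def}

To a scheme we associate $\lambda=a\jp p^2$, $q=ar$, $\Gamma=\rho^2\jp p^{-2}$ and
\[
\fc_1=\sum_p\Gamma(p),\qquad
\fc_2=\frac23+\sum_{(k_1,k_2)\ne(0,0)}\frac{2\,\Gamma(k_1)\Gamma(k_2)\,q(k_1+k_2)}{\lambda(k_1)+\lambda(k_2)+\lambda(k_1+k_2)} .
\]
Take $a\in\{1,|p|^2\}$, $r=1$ and $\rho=\rho_0(p/N)$ with $\rho_0\in C_c^\infty$. Let $\xi$ be a scalar space-time white noise and consider
\begin{equation}\label{moll}
\partial_tX=-a\Big(-\Delta X+\frac13X^3-(\fc_1-\fc_2+A)X\Big)+\sqrt{2a}\,\rho\,\xi,\qquad X(0)=\rho x,\quad x\in\cC^{-\eta}.
\end{equation}
We shall see in Section \ref{S22} that the solutions converge in probability as $N\to\infty$, up to an explosion time. For $a=|p|^2$ the limit is, by definition, the solution of \eqref{SCH}. This is the usual meaning of a renormalized equation \cite{Ha}.

For $a=1$ the limit is the dynamical $\Phi^4_3$ model \cite{Ha,CC}. It has a unique invariant probability measure $\nu_A$, the $\Phi^4_3$ measure \cite{MW2,HM,HSch}. This measure is the limit of the nearest-neighbour lattice $\phi^4$ measures, with uniformly bounded moments (\cite{GH} and \cite[Theorem 2.2]{HSt}). By Griffiths' second inequality and the positivity of the kernel of $(1-\Delta)^{-s}$, it follows that
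\begin{equation}\label{mono}
\Phi(A):=\int\|X\|_{H^{-s}}^2\,d\nu_A\quad\text{is finite and nondecreasing in }A .
\end{equation}

The schemes attached to the lattice model, which we call \emph{Kac schemes}, have any mobility and
\begin{equation}\label{kac}
\Gamma(p)=\frac{\delta^2\hat K(\delta p)}{1-(1-\delta^2)\hat K(\delta p)},\qquad r=\rho^2=\jp p^2\,\Gamma .
\end{equation}
We have $1-\hat K(k)=|k|^2+O(|k|^4)$ and $\min(1,|k|^2)\lesssim1-\hat K(k)\le|k|^2$. Hence
\begin{equation}\label{rbound}
|\nabla^kr|\lesssim_{k,l}\jp p^{-k}(1+\delta|p|)^{-l},\qquad r(p)\ge\hat K(\delta p),\qquad\sup_{|p|\le\delta^{-1/2}}|r(p)-1|\to0 .
\end{equation}
Here $q=\lambda\Gamma$. Symmetrizing the sum which defines $\fc_2$, we find constants that do not depend on the mobility:
\begin{equation}\label{const}
\fc_1=\sum_p\Gamma(p)\asymp\delta^{-1},\qquad\fc_2=\frac23\sum_{k_1+k_2+k_3=0}\Gamma(k_1)\Gamma(k_2)\Gamma(k_3)\asymp\ln\frac1\delta .
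\end{equation}

\begin{Th}\label{Th:main}
Let $A\in\R$ and, with the constants \eqref{const},
\[
\beta=\beta_N=1+\gamma^6(\fc_1-\fc_2+A)+o(\gamma^6).
\]
The solution $X$ of \eqref{SCH} with initial law $\nu_A$ is global, stationary and reversible. If $\sigma(0)$ has law $\mu_N$, then for every $T>0$ the process $\Xi(\sigma(\cdot))$ converges in law to $X$ in $D([0,T];\mathcal D'(\T))$.
\end{Th}

We use four classical properties of Ising ferromagnets in zero field.
\begin{itemize}
\item Products of spins have nonnegative expectations and covariances (Griffiths, see \cite[Chapter 4]{GJ}).
\item Fourth cumulants of spins are nonpositive (Lebowitz, see \cite[Chapter 4]{GJ}).
\item $\E e^{F}\le e^{\E F^2/2}$ if $F$ is a linear combination of spins with nonnegative coefficients (Newman \cite{New}).
\item If $\mathsf J$ is the matrix of couplings, then $\E\sigma_x\sigma_y\le\sum_{k\ge0}(\mathsf J^k)_{xy}$ (Fisher \cite{Fi}).
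\end{itemize}
Implicit constants never depend on $N$, and $O(\delta^\infty)$ means $O(\delta^k)$ for every $k$. We write $B=2\pi\Z^3\cap(-\pi N,\pi N]^3$. Outside $B$ we have $\delta|p|\ge\delta^{-1/3}$, so that $\hat K(\delta p)$ and $r(p)$ are $O(\delta^\infty)$ there, even after summation against a polynomial.

\section{Proof of Theorem \ref{Th:main}}

\subsection{The stochastic terms}

Fix a scheme. For $z>0$ let $\Lambda(z)=z^2a(z)$, where $a$ is seen as a function of $|p|$. The only property of the mobility that matters, besides symbol estimates, is
\begin{equation}\label{growth}
(z/z')^{1.9}\le\Lambda(z)/\Lambda(z')\le(z/z')^4\qquad(z\ge z').
\end{equation}
Let $Z$ be the stationary solution of $\partial_tZ=-\lambda Z+\sqrt{2a}\,\rho\,\xi$. If $a(0)=0$, its zero mode is a constant in time, a standard Gaussian variable independent of $\xi$. Thus $\E\hat Z(t,p)\overline{\hat Z(0,p)}=\Gamma(p)e^{-|t|\lambda(p)}$. Let $\cH_k$ be the Hermite polynomials with variance $\fc_1$, and
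\[
Q_t=qe^{-t\lambda},\qquad If(t)=\int_{-\infty}^tQ_{t-t'}f(t')\,dt',\qquad Jf(t)=\int_0^tQ_{t-t'}f(t')\,dt' .
\]
We write $J^0$ for the operator $J$ with $r=1$. The collection $\bZ$ consists of the following processes, each measured in $C([0,T];\cC^{\alpha-\kappa})$:
\[
\begin{array}{c|c|c|c|c|c|c|c}
&Z&W=\cH_2(Z)&V=IW&Y=\frac13I\cH_3(Z)&Z\circ Y&U=W\circ V-\fc_2&U'=W\circ Y-\fc_2Z\\ \hline
\alpha&-\frac12&-1&1&\frac12&0&0&-\frac12
\end{array}
\]
We also include the norm of $Y$ in $C^{0.02}([0,T];L^\infty)$.

\begin{Le}\label{Le:trees}
Along a convergent sequence of schemes, $\bZ$ is bounded in all moments and converges in probability. The limit depends only on the limiting mobility.
\end{Le}

\begin{proof}
We follow the method of \cite{MWX}. Let $F$ be a translation invariant process in a finite Wiener chaos. By Gaussian hypercontractivity and Kolmogorov's criterion, all its moments in $C([0,T];\cC^{\alpha-\kappa})$ are bounded as soon as, for all small $\theta\ge0$,
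\begin{equation}\label{crit}
\E|\hat F(t,p)|^2\lesssim\jp p^{-3-2\alpha+\kappa},\qquad
\E|\hat F(t,p)-\hat F(t',p)|^2\lesssim|t-t'|^\theta\jp p^{-3-2\alpha+\kappa+4\theta}.
\end{equation}
We use repeatedly that $\sum_k\jp k^{-\alpha_1}\jp{p-k}^{-\alpha_2}\lesssim\jp p^{3-\alpha_1-\alpha_2}$ if $\alpha_1,\alpha_2<3<\alpha_1+\alpha_2$. Let $\chi(k,l)$ be the symbol of $\circ$. If the factor $\chi(k,p-k)$ is inserted, then $\jp k\asymp\jp{p-k}\gtrsim\jp p$ and the condition $\alpha_1+\alpha_2>3$ suffices.

\Step1 Since $\Gamma(p)$ and $\int_0^\infty|Q_t(p)|dt$ are $O(\jp p^{-2})$, the variances of $\hat Z,\hat W,\hat V$ are bounded by $\jp p^{-2},\jp p^{-1},\jp p^{-5}$. Next,
\[
\E|\hat Y(p)|^2\lesssim\jp p^{-4}\sum_{k_1+k_2+k_3=p}\ \prod_i\jp{k_i}^{-2}\,\min\Big(1,\frac{\lambda(p)}{\sum_i\lambda(k_i)}\Big)\lesssim\jp p^{-4}.
\]
Indeed each dyadic range of $\max_i\jp{k_i}\gtrsim\jp p$ contributes $O(1)$ without the last factor, which is $O((\jp p/\max_i\jp{k_i})^{1.9})$. Writing $Y(t)=e^{-(t-t')\lambda}Y(t')+\frac13\int_{t'}^tQ_{t-t''}\cH_3(Z(t''))dt''$, the same sum bounds the variance of an increment by $\jp p^{-4}\min(1,|t-t'|\lambda(p))$. This gives \eqref{crit} for $Y$ and its H\"older regularity in time. The increments of $Z,W,V$ are bounded by using $1-e^{-|t|\lambda(k)}\lesssim|t|^\theta\jp k^{4\theta}$.

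\Step2 We expand the three resonant products by Wick's formula. The variances of the terms without contraction, in $Z\circ Y$, $U$, $U'$, are bounded by
\[
\sum_{k+l=p}\chi(k,l)\jp k^{-2}\jp l^{-4}\lesssim\jp p^{-3},\quad
\sum_{k+l=p}\chi(k,l)\jp k^{-1}\jp l^{-5}\lesssim\jp p^{-3},\quad
\sum_{k+l=p}\chi(k,l)\jp k^{-1}\jp l^{-4}\lesssim\jp p^{-2}.
\]
In a term with one contraction, let $l$ be the frequency of the factor which is integrated in time, and $k$ the total frequency of its uncontracted legs. After integration in time, the coefficient is at most
\[
C\sum_{\jp l\gtrsim\jp p}\jp l^{-2}\jp{l-k}^{-2}\lesssim(\jp p+\jp k)^{-1}.
\]
By Minkowski's inequality in time, the three variances are bounded by $\jp p^{-2}\jp p^{-1}$,
\[
\sum_k\frac{\jp{p-k}^{-2}\jp k^{-2}}{(\jp p+\jp k)^2}\lesssim\jp p^{-3}\qquad\text{and}\qquad
\sum_k\frac{\jp{p-k}^{-2}\jp k^{-1}}{(\jp p+\jp k)^2}\lesssim\jp p^{-2}.
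\]

\Step3 For the terms with two contractions we set, with $k=k_1+k_2$,
\[
\varphi_p(t)=2\sum_{k_1,k_2}\chi(k,p-k)\,\Gamma(k_1)\Gamma(k_2)\,q(p-k)\,e^{-t(\lambda(k_1)+\lambda(k_2)+\lambda(p-k))}.
\]
The mean of $U$ is $\int_0^\infty\varphi_0-\fc_2$, which equals $0$ if $a=1$ and $-2/3$ otherwise. The first chaos of $\hat U'(t,p)$ is
\[
\int_0^\infty\varphi_p(t')\big(\hat Z(t-t',p)-\hat Z(t,p)\big)dt'+\Big(\int_0^\infty\varphi_p-\fc_2\Big)\hat Z(t,p).
\]
The increment of $\hat Z$ has $L^2$ norm $O(\jp p^{-1}(t'\lambda(p))^{1/2})$. By \eqref{growth}, the first term has norm at most $C\jp p^{-1}\sum_{\jp k\gtrsim\jp p}\jp k^{-3}(\jp p/\jp k)^{0.95}\lesssim\jp p^{-1}$.

In $\int\varphi_p-\int\varphi_0$, the frequencies $|k|\le2|p|$ contribute $O(\ln(1+\jp p))$. For $|k|>2|p|$ we have $|\chi(k,p-k)-1|\lesssim|p|/|k|$, and the gradient of $l\mapsto q(l)/(\lambda(k_1)+\lambda(k_2)+\lambda(l))$ is $O(\jp l^{-3})$. These frequencies contribute at most $C\sum_{|k|>2|p|}\jp k^{-1}|p|\jp k^{-3}\lesssim1$.

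This proves the first bound in \eqref{crit}. For the second one we replace one factor by its increment in each of the above sums, all of which converge with room to spare.

Finally, each term of these series converges in $L^2$ along the sequence of schemes, and the majorants do not depend on the scheme. By dominated convergence each Fourier coefficient converges in $L^2$ to the same series with $r=\rho=1$ and the limiting mobility. We conclude by interpolation with the uniform bounds.
\end{proof}

\subsection{Pathwise stability}\label{S22}

We consider solutions, smooth in space, of
\begin{equation}\label{gen}
\partial_tX=-\lambda X-q\Big(\frac13\cH_3(X)+(\fc_2+b)X+f_1w+f_2w^2\Big)-ah+\sqrt{2a}\,\rho\,\xi,\qquad w=X-Z,
\end{equation}
where $b\in\R$ and $f_1,f_2,h$ are given functions. Equation \eqref{moll} is the case $b=-1-A$, $f_1=f_2=h=0$.

For $0<t\le1$ let $n(t)=\Lambda^{-1}(1/t)$ be the frequency which relaxes in time $t$. By \eqref{growth}, $t^{-1/4}\le n(t)\lesssim t^{-1/1.9}$, and $n(t')\le(t/t')^{1/1.9}n(t)$ for $t'\le t$. For $T\le1$ we set
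\begin{gather*}
[v]_T=\sup_{0<t\le T}\Big(\frac{\|v(t)\|_\infty}{n(t)^\eta}+\frac{\|v(t)\|_{0.9}}{n(t)^{\eta+0.9}}\Big)+\sup_{0<t'<t\le T}\frac{\|v(t)-v(t')\|_\infty}{|t-t'|^{0.02}\,n(t')^{\eta+0.08}},\qquad
[u]'_T=\sup_{0<t\le T}\frac{\|u(t)\|_{1.1}}{n(t)^{\eta+1.1}} .
\end{gather*}

\begin{Le}\label{Le:sch}
We have $[e^{-t\lambda}x]_T+[e^{-t\lambda}x]'_T\lesssim\|x\|_{-\eta}$. Let $-1.01\le\alpha\le-0.5$, let $0\le\omega\le\min(1.7,\alpha+2+\eta)$, and assume that $\|f(t)\|_\alpha\le n(t)^\omega$ on $(0,T]$. Then
\[
\|Jf(t)\|_{\alpha'}\lesssim n(t)^{\omega+\alpha'-\alpha-2}\quad(\alpha+0.1\le\alpha'\le\alpha+2),\qquad[Jf]_T\lesssim n(T)^{\omega-\alpha-2-\eta}.
\]
\end{Le}

\begin{proof}
Let $\Lambda_j=\Lambda(2^j)$. By the symbol estimates and Poisson summation, for $t\le1$ the kernels of $\Delta_je^{-t\lambda}$, $\Delta_j(1-e^{-t\lambda})$ and $\Delta_jQ_t$ have $L^1$ norms bounded by constant multiples of
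\begin{equation}\label{blocks}
e^{-ct\Lambda_j},\qquad\min(1,t\Lambda_j),\qquad2^{-2j}\Lambda_je^{-ct\Lambda_j}.
\end{equation}
A weight $|x|^\theta$, $0\le\theta\le1$, gains a factor $2^{-j\theta}$. Splitting the time integral at $t/2$ and using $\omega<1.9$, we get
\[
\|\Delta_jJf(t)\|_\infty\lesssim2^{-j(\alpha+2)}n(t)^\omega\min(1,t\Lambda_j),\qquad\text{with }\min(1,t\Lambda_j)\le\min\big(1,(2^j/n(t))^{1.9}\big).
\]
This gives the bounds in $\cC^{\alpha'}$ and in $L^\infty$. For $t'<t\le2t'$ we obtain in the same way
\[
\|\Delta_j(Jf(t)-Jf(t'))\|_\infty\lesssim2^{-j(\alpha+2)}n(t')^\omega\big((t-t')\Lambda_j\big)^{0.02}\min(1,t'\Lambda_j)^{0.98}.
\]
Since $\Lambda_j\lesssim2^{4j}$, the sum over $j$ is $O(|t-t'|^{0.02}n(t')^{\omega-\alpha-2+0.08})$. For $t>2t'$ the $L^\infty$ bound suffices, because $t'n(t')^4\ge1$. The estimates on $e^{-t\lambda}x$ follow directly from \eqref{blocks}.
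\end{proof}

\begin{Prop}\label{Pr:path}
Consider a convergent sequence of schemes. For every $R\ge1$ there is $\tau(R)\in(0,1]$ with the following properties. Let $X$ solve \eqref{gen} on $[0,T]$, $T\le\tau(R)$. Assume that the norm of $\bZ$ and
\[
\|X(0)\|_{-\eta},\qquad|b|,\qquad\sup_t\|f_1\|_{-0.1},\qquad\sup_t\|f_2\|_\infty,\qquad n(T)^{-2}\sup_t\|h\|_{-\eta}
\]
are at most $R$.
\begin{enumerate}
\item[i)] The function $v=X-Z+Y$ satisfies $[v]_T\lesssim R$ and
\[
v(t)=e^{-t\lambda}v(0)-\vartheta(t)-J^0h(t),\qquad\sup_{t\le T}\|\vartheta(t)\|_{-1/2}\lesssim_RT^{0.07}.
\]
\item[ii)] Assume also that, along the sequence, $\bZ$ and $b$ converge, $X(0)$ converges in $\mathcal D'$, and $f_1,f_2,h$ tend to $0$ in $\cC^{-0.1},L^\infty,\cC^{-\eta}$ uniformly in time. Then $X(t)$ converges in $\cC^{-1/2-\kappa}$ for each $t\in(0,T]$. The limit depends only on the limits of $X(0)$, $\bZ$, $b$ and of the mobility.
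\end{enumerate}
\end{Prop}

\begin{proof}
\Step1 We have $w=v-Y$ and $\frac13\cH_3(X)=\frac13\cH_3(Z)+Ww+Zw^2+\frac13w^3$. Set
\[
u=v+J(w\prec W),\qquad D_j=\Delta_jJ(w\prec W)-w\,\Delta_jV .
\]
Then
\[
W\circ w+\fc_2(Z+w)=-U'-wU-\sum_{|i-j|\le1}\Delta_iW\,D_j+W\circ u ,
\]
and \eqref{gen} becomes the system
\begin{equation}\label{sys}
v=u-J(w\prec W),\qquad u=e^{-t\lambda}v(0)-JG-J^0h,
\end{equation}
where
\begin{align*}
G={}&W\prec w-U'-wU-\sum_{|i-j|\le1}\Delta_iW\,D_j+W\circ u\\
&+ZY^2-2(ZY)v+Zv^2+\tfrac13w^3+b(Z+w)+f_1w+f_2w^2 .
\end{align*}
Here $ZY$ and $ZY^2$ are continuous functions of $\bZ$ with values in $\cC^{-1/2-\kappa}$. For the second product we apply the commutator estimate to $(Y\prec Y)\circ Z$.

\Step2 Let $\mathcal N=[v]_T+[u]'_T$. We claim that
\begin{equation}\label{Gb}
\|G(t)\|_{-0.6}\lesssim(R+\mathcal N)^3n(t)^{1.62},\qquad\|w\prec W(t)\|_{-1-\kappa}\lesssim(R+\mathcal N)^2n(t)^\eta .
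\end{equation}
By interpolation, $\|v(t)\|_\alpha\lesssim\mathcal Nn(t)^{\eta+\alpha}$ for $0<\alpha\le0.9$. We estimate $W\prec w$, $wU$ and $f_1w$ with $\|w\|_{0.41}$, and $W\circ u$ with $\|u\|_{1.1}$. We estimate $(ZY)v$ with $\|v\|_{0.6}$ and $Zv^2$ with $\|v\|_\infty\|v\|_{0.6}$. The powers of $w$ are estimated in $L^\infty$. No exponent of $n(t)$ exceeds $2\eta+0.6=1.62$.

There remains $D_j$. Let $Q^j_t$ be the kernel of $\Delta_jQ_t$ and $w_k=\sum_{i\le k-2}\Delta_iw$. Since $V=JW+e^{-t\lambda}V(0)$,
\begin{align*}
D_j(t,x)={}&\sum_{|k-j|\le C}\int_0^t\!\!\int Q^j_{t-t'}(x-y)\big(w_k(t',y)-w(t,x)\big)\Delta_kW(t',y)\,dy\,dt'\\
&-w(t,x)\,\Delta_je^{-t\lambda}V(0)(x).
\end{align*}
The difference in the integral is bounded by
\[
C(R+\mathcal N)\,n(t')^{0.59}\big(2^{-0.08k}+|x-y|^{0.08}+|t-t'|^{0.02}\big).
\]
We use \eqref{blocks}, together with $\Lambda_j^{-0.02}\lesssim2^{-0.038j}$ and $e^{-ct\Lambda_j}\lesssim(n(t)2^{-j})^{0.03}$. This gives
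\begin{equation}\label{Dj}
\|D_j(t)\|_\infty\lesssim(R+\mathcal N)^2\,2^{-1.02j}\,n(t)^{0.59}.
\end{equation}
So $\sum\Delta_iW\,D_j$ converges geometrically in $L^\infty$, and \eqref{Gb} is proved.

Lemma \ref{Le:sch} now yields
\[
\mathcal N\le CR+Cn(T)^{-0.29}(R+\mathcal N)^3 .
\]
The same inequality holds on every shorter interval. For a smooth solution, $\mathcal N$ is continuous in $T$ and tends to $0$ with $T$. Since $n(T)\ge T^{-1/4}$, we get $\mathcal N\le2CR$ for $T\le\tau(R)$. The bound on $\vartheta=J(w\prec W)+JG$ is Lemma \ref{Le:sch} with $\alpha'=-1/2$. This proves i).

\Step3 By the Arzel\`a--Ascoli theorem, along a subsequence $v$ converges in $\cC^{0.8}$, locally uniformly on $(0,T]$. The symbols converge pointwise, and the time integrals are dominated by $Ct^{-1.62/1.9}$. Hence $J(w\prec W)(t)$ and each $D_j(t)$ converge. It follows that $u(t)$ converges in $\cC^{1.05}$ and, by \eqref{Dj}, that $G(t)$ converges in $\cC^{-0.7}$. The limit $(v,u)$ solves \eqref{sys} for the limiting data, with $\mathcal N\le2CR$.

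The estimates of Step 2 are multilinear. So the difference of two such solutions satisfies $\mathcal N_{\rm diff}\lesssim n(T)^{-0.29}R^2\mathcal N_{\rm diff}$, and it vanishes if $\tau(R)$ is small enough. Therefore the whole sequence converges.
\end{proof}

We can apply ii) again from time $T$, and so on. This defines a maximal solution on an interval $[0,t_*)$, to which every sequence as in ii) converges at each time. In particular the solutions of \eqref{moll} converge to it. They exist as long as needed, since i) rules out blow-up in $L^\infty$. We shall use the following criterion: \emph{if a sequence as in ii) has a subsequence bounded in $C([0,T];\cC^{-\eta})$, then $t_*\ge T$.} Indeed, the steps can then be given a fixed length up to time $T$.

\subsection{The auxiliary diffusions}

From now on we use the Kac schemes \eqref{kac}, and $|\beta-1|\lesssim\delta$. Let $\sigma$ have law $\mu_N$. Let $\zeta$ be an independent centred Gaussian field on $\T$ with covariance $\delta^2K_\delta(x-y)$. The Hubbard--Stratonovich field is
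\[
X=\sqrt\beta\,\Xi(\sigma)+\zeta ,
\]
and we call $\pi_N$ its law. By the Cameron--Martin formula, the law of $(\sigma,X)$ has a density proportional to $\exp(\sqrt\beta\,\delta\sum_y\sigma_yX(y))$ with respect to the product of the counting measure and the law of $\zeta$. This has two consequences. Given $X$, the spins are independent, with means
\[
m_y=\tanh\big(\sqrt\beta\,\delta X(y)\big).
\]
And $\pi_N$ has a density proportional to $\prod_y\cosh(\sqrt\beta\,\delta X(y))$ with respect to the law of $\zeta$.

A \emph{cylinder function} is a smooth function, bounded with its derivatives, of finitely many continuous linear forms on $H^2(\T)$. Given a mobility $a$, consider on these functions the form
\[
\cE^a(g)=\int\sum_pq(p)\,|\widehat{Dg}(p)|^2\,d\pi_N ,
\]
where $Dg$ is the derivative, seen as a distribution. By \cite{AR} it is closable, and its closure is the Dirichlet form of a $\pi_N$-reversible diffusion which solves
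\begin{equation}\label{sde}
\partial_tX=-\lambda X-q\Big((\delta^{-2}-1)X-\delta^{-3}\sqrt\beta\;\Pi\tanh(\sqrt\beta\,\delta X)\Big)+\sqrt{2q}\,\xi .
\end{equation}
Here $\Pi\phi$ is the measure with mass $N^{-3}\phi(y)$ at each $y\in\T_N$. We have used that $\delta^{-2}\hat K(\delta p)^{-1}=\Gamma^{-1}+\delta^{-2}-1$; the modes with $\hat K(\delta p)=0$ vanish identically. The nonlinearity is globally Lipschitz on $H^2$, so the solution is strong and unique. It is smooth in space. We always start it from $\pi_N$, and we set
\[
\Phi_N(\beta)=\E\|X\|_{H^{-s}}^2 .
\]

\begin{Le}\label{Le:apriori}
Assume that $\Phi_N(\beta)$ is bounded along a sequence. Then $\E\|X\|^4_{H^{-s}}$ is bounded. Moreover, for all $T>0$, $\ell\ge1$ and integers $k\ge0$,
\[
\E\sup_{t\le T}\|X(t)\|_{-0.503}^\ell\lesssim1,\qquad\E\sup_{t\le T}\|\nabla^kX(t)\|_\infty^\ell\lesssim\delta^{-(k+0.503)\ell}.
\]
\end{Le}

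\begin{proof}
All moments of $X$ are nonnegative. With Newman's inequality this gives, for any test function $\phi$,
\[
\|\langle X,\phi\rangle\|_{L^\ell}\lesssim_\ell\|\langle X,|\phi|\rangle\|_{L^2}.
\]
The first claim follows by Minkowski's inequality, since $(1-\Delta)^{-s/2}$ has a positive kernel.

The kernel of $\Delta_j$ is dominated by the periodization $\phi_j$ of $C2^{3j}(1+|2^jx|^2)^{-10}$, and $\int\E(\phi_j*X)^2dx\lesssim2^{2sj}\Phi_N$. Let $2^j\le N$. A shift by less than one lattice cell changes $\phi_j$ by a bounded factor, and $\pi_N$ is invariant under lattice translations. So the last bound also holds at every point $x$. On the other hand $\|\nabla^k\Xi\|_\infty\lesssim\delta^{-1-k}$, and $\nabla^k\zeta(x)$ has variance $O(\delta^{-1-2k})$. Therefore, for all $j$ and $k$,
\[
\|\Delta_jX(x)\|_{L^\ell}\lesssim\min\big(2^{sj},\,\delta^{-1}(\delta2^j)^{-k}\big).
\]
By the forward-backward martingale decomposition \cite{LZ}, an increment of $\langle X,\phi\rangle$ is the average of two Gaussian variables of variance $2|t-t'|\langle\phi,q\phi\rangle$. Hence
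\[
\|\Delta_jX(t,x)-\Delta_jX(t',x)\|_{L^\ell}\lesssim2^{5j/2}|t-t'|^{1/2}.
\]
We interpolate between the two bounds, with a small weight on the second. Then we apply Bernstein's inequality and Kolmogorov's criterion with $\ell$ large, and we sum over $j$ with $k$ large.
\end{proof}

Define
\[
A_N(\beta)=\delta^{-2}(\beta-1)-\beta^2\fc_1+2\beta^3\delta^2\fc_1^2+\fc_2 .
\]
For large $N$ this function is increasing on the range $|\beta-1|\lesssim\delta$, where it is $O(\delta^{-1})$. For the sequence $\beta_N$ of Theorem \ref{Th:main} we have $\beta_N^2\fc_1=\fc_1+2\delta^2\fc_1^2+o(1)$, so that $A_N(\beta_N)\to A$.

\begin{Le}\label{Le:form}
Assume that $\Phi_N(\beta)$ is bounded. Then $X$ solves \eqref{gen} with $b=-1-A_N(\beta)$. The functions $f_1,f_2,h$ tend to $0$ in probability in $\cC^{-0.1},L^\infty,\cC^{-\eta}$, uniformly on bounded time intervals.
\end{Le}

\begin{proof}
We use $\tanh y=y-y^3/3+2y^5/15+O(|y|^7)$, $x^3=\cH_3+3\fc_1x$ and $x^5=\cH_5+10\fc_1\cH_3+15\fc_1^2x$. This gives
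\[
(\delta^{-2}-1)x-\delta^{-3}\sqrt\beta\tanh(\sqrt\beta\,\delta x)=\tfrac13\cH_3+(\fc_2+b)x+g_3\cH_3+g_5\cH_5+O(\delta^4|x|^7),
\]
with $g_3=O(\delta)$ and $g_5=O(\delta^2)$. We expand the terms in $g_3$ and $g_5$ around $Z$. With $\phi=\tanh(\sqrt\beta\,\delta X)$, we obtain \eqref{gen} with
\begin{gather*}
f_1=3g_3\cH_2(Z)+5g_5\cH_4(Z),\qquad|f_2|\lesssim\delta\Upsilon+\delta^2\Upsilon^3,\qquad\Upsilon=|X|+|Z|+\sqrt{\fc_1},\\
h=r\big(g_3\cH_3(Z)+g_5\cH_5(Z)+O(\delta^4|X|^7)\big)-\delta^{-3}\sqrt\beta\,r(\Pi\phi-\phi).
\end{gather*}
By Lemma \ref{Le:apriori} and its elementary analogue for $Z$, $\sup\Upsilon\le\delta^{-0.51}$ with probability tending to $1$. This takes care of $f_2$ and of $\delta^4|X|^7$.

By \eqref{rbound}, $\Gamma(p)\lesssim\delta^{-\alpha}\jp p^{-2-\alpha}$ for $0\le\alpha\le1$. Taking $\alpha=1-\varepsilon/k$ and convolving $k$ times,
\[
\E|\widehat{\cH_k(Z)}(p)|^2\lesssim\delta^{\varepsilon-k}\jp p^{\varepsilon-3}.
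\]
Increments in time cost a factor $|t-t'|^\theta\jp p^{4\theta}$. Choose $\varepsilon=1.01$ for $k=3,5$ and $\varepsilon=0.1$ for $k=2,4$. By \eqref{crit}, the corresponding terms of $h$ are $O(\delta^{0.005})$ in $\cC^{-\eta}$, and $f_1$ is $O(\delta^{0.05})$ in $\cC^{-0.1}$.

Finally, the Fourier coefficients of $\Pi\phi-\phi$ are $\sum_{l\in\Z^3\setminus0}\hat\phi(p+2\pi Nl)$. They are bounded by $2$. For each $k$, $\sup|\nabla^k\phi|\lesssim\delta^{-k}$ with probability tending to $1$. So for $p\in B$ and $k\ge4$ these coefficients are $O((\delta N)^{-k})=O(\delta^{k/3})$. Since $r$ is negligible outside $B$, the last term of $h$ tends to $0$ uniformly.
\end{proof}

\begin{Prop}\label{Pr:diff}
Consider a convergent sequence of Kac schemes. Assume that $\Phi_N(\beta)$ is bounded, that $A_N(\beta)\to A'\in\R$, and that $\pi_N\to\nu$ weakly in $\cC^{-\eta}$. Then the limit of \eqref{moll}, with the limiting mobility, parameter $A'$ and initial law $\nu$, is global. On a suitable probability space, with a noise independent of all the initial conditions, the solutions of \eqref{sde} converge to it in probability in $\cC^{-1/2-\kappa}$ at each time $t>0$.
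\end{Prop}

\begin{proof}
By Skorokhod's theorem we may assume that the initial conditions converge almost surely. We drive all the equations by one independent noise. By Lemmas \ref{Le:trees} and \ref{Le:form}, every subsequence has a further subsequence along which the hypotheses of Proposition \ref{Pr:path} ii) hold almost surely. By Lemma \ref{Le:apriori} and Fatou's lemma, $\liminf\sup_{t\le T}\|X(t)\|_{-\eta}<\infty$ almost surely along it. The criterion at the end of Section \ref{S22} gives $t_*\ge T$, and $T$ is arbitrary.
\end{proof}

\subsection{Convergence of the invariant measures}

\begin{Prop}\label{Pr:stat}
For $\beta_N$ as in Theorem \ref{Th:main}, $\Phi_N(\beta_N)$ is bounded and $\pi_N\to\nu_A$ weakly in $\cC^{-\eta}$.
\end{Prop}

\begin{proof}
In this proof we use the mobility $a=1$.

\Step1 \emph{We have $\Phi_N(1-\delta)\to0$.} The Fourier transform of $N^{-3}K_\delta$ on the lattice is $\tilde K(p)=\sum_{l\in\Z^3}\hat K(\delta(p+2\pi Nl))$. For $p\in B$ it equals $\hat K(\delta p)+O(\delta^\infty)$. Fisher's bound and the positivity of the kernel of $(1-\Delta)^{-s}$ give
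\[
\Phi_N(1-\delta)\lesssim\sum_p\jp p^{-2s}\frac{\delta^2\hat K(\delta p)}{1-(1-\delta)\tilde K(p)}\lesssim\sum_p\frac{\jp p^{-2s}}{\delta^{-1}+|p|^2}+O(\delta^\infty).
\]
This tends to $0$ because $s>1/2$.

\Step2 \emph{If $\Phi_N(\beta)$ is bounded and $A_N(\beta)\to A'\in\R$, then $\pi_N\to\nu_{A'}$ and $\Phi_N(\beta)\to\Phi(A')$.} By Lemma \ref{Le:apriori}, $(\pi_N)$ is tight in $\cC^{-\eta}$. By Proposition \ref{Pr:diff}, every limit point is invariant for the dynamical $\Phi^4_3$ model, hence equal to $\nu_{A'}$. The convergence at time $1$ holds in $\cC^{-1/2-\kappa}\subset H^{-s}$, and $\E\|X\|_{H^{-s}}^4$ is bounded. The second claim follows.

\Step3 \emph{There is a constant $C_0$, depending only on $K$, such that $\limsup\Phi_N(\beta)\le C_0$ whenever $\Phi_N(\beta)$ is bounded and $A_N(\beta)\to-\infty$.} Now $b\to+\infty$ and $b\lesssim\delta^{-1}$. Let $T=1/b$, so that $n(T)^2=b$. Let $\Omega_R$ be the event that, on $[0,1]$, the norms of $\bZ,f_1,f_2,h$ and the norm of $X$ in $\cC^{-\eta}$ are at most $R$. By the previous lemmas, $\limsup_N\mathbb P(\Omega_R^c)\to0$ as $R\to\infty$.

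On $\Omega_R$ we apply Proposition \ref{Pr:path} i) with $(b,h)$ replaced by $(0,h+brX)$. It gives
\[
X=Z-Y-\vartheta'+y,\qquad y=e^{-t\lambda}v(0)-bJX,
\]
where $\vartheta'=\vartheta+J^0h$ tends to $0$ in $H^{-s}$, uniformly on $[0,T]$. Thus
\[
\partial_ty=-(\lambda+br)y-br(Z-Y-\vartheta').
\]
We have $\lambda+br\ge b/2$ for large $N$. Indeed $r\ge1/2$ when $\delta|p|$ is below a small constant, and $\lambda\gtrsim\delta^{-2}$ otherwise. Since $bT=1$, we get on $\Omega_R$
\[
\|X(T)\|_{H^{-s}}\le e^{-1/2}\|X(0)\|_{H^{-s}}+C\sup_{t\le1}\|Z-Y\|_{H^{-s}}+o(1),
\]
with $C$ independent of $R$. We take $L^2$ norms, and control the contribution of $\Omega_R^c$ by the fourth moment. Letting $N\to\infty$, then $R\to\infty$, and using stationarity and Lemma \ref{Le:trees}, we obtain $(1-e^{-1/2})\limsup\Phi_N^{1/2}\le C'$, with $C'$ depending only on $K$.

\Step4 Let $C_1=1+\max(C_0,\Phi(A))$, and suppose that $\Phi_N(\beta_N)>C_1$ along a subsequence. By Step 1 and continuity in $\beta$, there are $\beta_N'\in[1-\delta,\beta_N]$ with $\Phi_N(\beta'_N)=C_1$. Along a further subsequence, $A_N(\beta'_N)\to A'\in[-\infty,A]$. Step 3 excludes $A'=-\infty$. Step 2 then gives $C_1=\Phi(A')$, which contradicts \eqref{mono}. So $\Phi_N(\beta_N)$ is bounded, and Step 2 applies to it.
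\end{proof}

\subsection{Comparison of the Dirichlet forms}

We now fix $\beta=\beta_N$. We write $\cE^+$ for the form with mobility $|p|^2$, and $\cE^-$ for the form with mobility $a_M$, $M=\ln N$. For a function $\phi$ on $\T_N$ let $\tilde\phi(p)=\sum_y\phi_ye^{-ip\cdot y}$ and $|\phi|^2=\sum_y\phi_y^2$. We have
\begin{equation}\label{pars}
|\nabla\phi|^2:=\sum_{e=\{x,y\}}(\phi_x-\phi_y)^2=N^{-3}\sum_{p\in B}\varpi(p)|\tilde\phi(p)|^2,\qquad\varpi(p)=4\sum_{i=1}^3\sin^2\frac{p_i}{2N}.
\end{equation}

\begin{Prop}\label{Pr:up}
Uniformly over cylinder functions $g$ with $|g|\le1$, the function $f(\sigma)=\E[g(X)|\sigma]$ satisfies
\[
\cE(f)^{1/2}\le(1+o(1))\,\cE^+(g)^{1/2}+o(1).
\]
\end{Prop}

\begin{proof}
For $e=\{x,y\}$ we have $\nabla_ef=\E[g(X+k_e)-g(X)|\sigma]$, where
\[
k_e=\sqrt\beta\,\delta^3(\sigma_y-\sigma_x)\big(K_\delta(\cdot-x)-K_\delta(\cdot-y)\big).
\]
The squared Cameron--Martin norm of $k_e$ for $\zeta$ is at most $C\delta^4K_\delta(0)=O(\delta)$. Let $\mathcal O=\{\phi:\|\nabla\phi\|_\infty\le C\delta^{-2}\}$, with $C$ large. Outside the event $\{\|\nabla\zeta\|_\infty>\delta^{-2}\}$, which has probability $O(\delta^\infty)$, the segment from $X$ to $X+k_e$ lies in $\mathcal O$. Therefore
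\begin{align*}
|\nabla_ef|&\le\int_0^1\E\big[(|\langle Dg,k_e\rangle|\mathbf 1_{\mathcal O})(X+tk_e)\,\big|\,\sigma\big]dt+O(\delta^\infty)\\
&\le(1+o(1))\,\E\big[(\langle Dg,k_e\rangle^2\mathbf 1_{\mathcal O})(X)\,\big|\,\sigma\big]^{1/2}+O(\delta^\infty),
\end{align*}
by the Cameron--Martin formula and the Cauchy--Schwarz inequality. For $X\in\mathcal O$ we have $|m_x-m_y|\lesssim\gamma$, and so
\[
\E[(\sigma_x-\sigma_y)^2|X]=2-2m_xm_y\le2+\tfrac12(m_x-m_y)^2=2+o(1).
\]
With $\phi=K_\delta*Dg$ restricted to $\T_N$, it follows that
\[
\cE(f)^{1/2}\le(1+o(1))\big(\Theta\delta^6\,\E|\nabla\phi|^2\big)^{1/2}+o(1).
\]
Writing $p_l=p+2\pi Nl$, we have
\[
|\tilde\phi(p)|^2=N^6\Big|\sum_l\hat K(\delta p_l)\widehat{Dg}(p_l)\Big|^2\le(1+o(1))N^6\sum_l\hat K(\delta p_l)|\widehat{Dg}(p_l)|^2,
\]
and $\varpi(p)\le|p_l|^2/N^2$ for all $l$. We conclude with \eqref{pars}, $\hat K(\delta p)\le r(p)$ and $\Theta\delta^6N=1$.
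\end{proof}

The converse inequality is the heart of the proof. It takes the place of a Boltzmann--Gibbs principle.

\begin{Prop}\label{Pr:low}
Uniformly over functions $f$ of $\sigma$ with $|f|\le1$, the cylinder function $g(X)=\E[f|X]$ satisfies
\[
\cE^-(g)^{1/2}\le(1+o(1))\,\cE(f)^{1/2}+o(1).
\]
\end{Prop}

\begin{proof}
Given $X$, we expand $f$ in the orthogonal basis of the product measure:
\[
f=\sum_{S\subset\T_N}v_S\prod_{y\in S}(\sigma_y-m_y),\qquad\sum_Sv_S^2\prod_{y\in S}(1-m_y^2)\le1 .
\]
Write $v=(v_{\{y\}})_y$. The derivative $Dg$ is the measure with mass $\sqrt\beta\,\delta u_y$ at $y$, where
\[
u_y=\mathrm{Cov}(f,\sigma_y|X)=(1-m_y^2)v_y .
\]
Note that $|u|\le1$. Hence
\[
\cE^-(g)=\E\|u\|_q^2+O(\delta^\infty),\qquad\text{where }\|\phi\|_q^2=\beta\delta^2\sum_{p\in B}q(p)|\tilde\phi(p)|^2 .
\]
By Lemma \ref{Le:apriori}, outside an event of probability $O(\delta^\infty)$ we have $\|X\|_\infty\le\delta^{-0.51}$ and $\|\nabla X\|_\infty\le\delta^{-1.51}$. The exceptional event contributes $O(\delta^\infty)$, because $\|u\|_q^2\lesssim\delta^{-3}$. So we may assume that
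\begin{equation}\label{good}
\max_y|m_y|\lesssim\delta^{0.49},\qquad\theta:=\max_{e=\{x,y\}}|m_x-m_y|\le\gamma^{2.4}.
\end{equation}
Then $\sum_{|S|\le4}v_S^2\lesssim1$.

\Step1 \emph{The gradient of $v$.} For $e=\{x,y\}$ let $d_ef$ be half the difference between the values of $f$ at $(\sigma_x,\sigma_y)=(1,-1)$ and at $(\sigma_x,\sigma_y)=(-1,1)$. This is a function of the other spins. Its coefficient on a set $S$ disjoint from $e$ is
\begin{equation}\label{walsh}
v_{S\cup\{x\}}-v_{S\cup\{y\}}+(m_x-m_y)\,v_{S\cup e}.
\end{equation}
Let $\mathcal D=\sum_e\E[(d_ef)^2|X]$. We have $\E[(\nabla_ef)^2|X]=2(1-m_xm_y)\E[(d_ef)^2|X]$ and $c_e=1+o(1)$. Therefore
\begin{equation}\label{Dcal}
\Theta\,\E\big[\mathcal D\,\mathbf 1_{\eqref{good}}\big]\le(1+o(1))\,\cE(f).
\end{equation}
For $k\ge2$ let
\[
\mathcal B_k=\sum_e\ \sum_{|S|=k-2,\ S\cap e=\emptyset}v_{S\cup e}^2 .
\]
By \eqref{walsh} with $S=\emptyset$,
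\begin{equation}\label{gradv}
|\nabla v|\le\mathcal D^{1/2}+\theta\,\mathcal B_2^{1/2}.
\end{equation}

The Green function of the three-dimensional discrete torus is bounded uniformly in $N$. This means that $\max_y\phi_y^2\lesssim|\nabla\phi|^2+N^{-3}|\phi|^2$. The inequality remains true on $\T_N\setminus S$ when $|S|\le2$, with only the edges disjoint from $S$ on the right. Indeed we can extend $\phi$ to each point of $S$ by its value at a neighbour outside $S$, and bypass $S$ by paths of bounded length.

We apply it to $\phi_y=v_{S\cup\{y\}}$ and sum over all $S$ with $|S|=k-1$, for $k=2,3$. Each such $S$ has at most $12$ neighbouring sites. With \eqref{walsh} we get
\[
\mathcal B_k\lesssim\sum_{|S|=k-1}\max_{y\notin S}v_{S\cup\{y\}}^2\lesssim\mathcal D+\theta^2\mathcal B_{k+1}+N^{-3}.
\]
Since $\mathcal B_4\lesssim1$, it follows that $\mathcal B_2\lesssim\mathcal D+\theta^4+N^{-3}$. Now $\Theta\theta^6\le\gamma^{0.4}$ and $\Theta\theta^2N^{-3}\le\gamma^{2.8}$. So \eqref{gradv} gives
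\begin{equation}\label{key}
\Theta^{1/2}|\nabla v|\le(1+o(1))(\Theta\mathcal D)^{1/2}+o(1).
\end{equation}

\Step2 \emph{From $v$ to $u$.} Let $\bar v$ be the average of $v$. Then $u=v-m^2(v-\bar v)-\bar v\,m^2$. The damping of the mobility gives
\begin{equation}\label{damp}
q(0)=0,\qquad q(p)\lesssim\min\big(M^2,\,M^{2.1}|p|^{-0.1}\big).
\end{equation}
We have $q\le(1+o(1))N^2\varpi$ on $B$. This follows from \eqref{rbound} for $|p|\le\delta^{-1/2}$, and from \eqref{damp} for larger $p$. Since $\delta^2N^5=\Theta$, \eqref{pars} yields
\[
\|v\|_q^2\le(1+o(1))\,\Theta|\nabla v|^2 .
\]
By \eqref{damp}, \eqref{good} and the Poincar\'e inequality $|v-\bar v|\lesssim N|\nabla v|$,
\[
\|m^2(v-\bar v)\|_q^2\lesssim\delta^2M^2N^3\,\delta^{1.96}\,N^2|\nabla v|^2=o(1)\,\Theta|\nabla v|^2 .
\]
In view of \eqref{Dcal} and \eqref{key}, it remains to show that the term $\bar v\,m^2$ is negligible.

\Step3 \emph{The conserved quantity.} The number $\bar v$ measures how $f$ depends on the total magnetization, and $\cE(f)$ does not control it. We only use $\bar v^2\lesssim N^{-3}$. Write $\{\phi\}_p=N^{-3}\tilde\phi(p)$, so that $\sum_{p\in B}|\{\phi\}_p|^2=N^{-3}|\phi|^2$. Since $m^2=\beta\delta^2X^2+O(\delta^4X^4)$, Lemma \ref{Le:apriori} gives
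\[
\E\big[\|\bar v\,m^2\|_q^2\,\mathbf 1_{\eqref{good}}\big]\lesssim\delta^{-2}\sum_{p\in B}q(p)\,\E|\{m^2\}_p|^2\lesssim\delta^2\sum_{p\in B\setminus0}q(p)\,\E|\{X^2\}_p|^2+M^2\delta .
\]
By \eqref{damp}, the frequencies $|p|>\delta^{-0.3}$ contribute at most
\[
C\delta^2M^{2.1}\delta^{0.03}\,\E\|X\|_\infty^4\lesssim M^{2.1}\delta^{0.018}.
\]
For the others, let $\mathcal G(x,y)=\E X(x)X(y)\ge0$. The inequalities of Griffiths and Lebowitz give $0\le\mathrm{Cov}(X(x)^2,X(y)^2)\le2\mathcal G(x,y)^2$. By invariance under lattice translations, for $p\in B\setminus0$,
\[
\E|\{X^2\}_p|^2\le2N^{-3}\sum_y\mathcal G(0,y)^2\le2\,\mathcal G(0,0)\,\E\{X\}_0^2\lesssim\delta^{-1.006}.
\]
We have used that $\E\hat X(0)^2\le\Phi_N$, and that $\{X\}_0-\hat X(0)$ is $O(\delta^\infty)$ in $L^2$ by Lemma \ref{Le:apriori}. There are $O(\delta^{-0.9})$ such frequencies, so they contribute $O(M^2\delta^{0.094})$. All these terms tend to $0$.
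\end{proof}

\subsection{Convergence of the semigroup and end of the proof}\label{S26}

Let $X^\pm$ be the stationary diffusions associated with $\cE^\pm$. From now on, $X^\infty$ denotes the solution of \eqref{SCH} with initial law $\nu_A$. Both sequences of schemes have the limiting mobility $|p|^2$, and they have the same constants \eqref{const}. By Propositions \ref{Pr:diff} and \ref{Pr:stat}, $X^\infty$ is global, and the finite-dimensional distributions of both $X^+$ and $X^-$ converge to those of $X^\infty$. In particular $X^\infty$ is stationary and reversible.

Call \emph{observable} a Lipschitz function of finitely many Fourier coefficients, bounded by $1$. Since $\E|\hat\zeta(p)|^2\le\delta^2$ and $\beta\to1$, we have $\E|F(X)-F(\Xi)|\to0$ for every observable $F$. Hence the law of $\Xi$ converges to $\nu_A$. We write $\Xi_t=\Xi(\sigma(t))$.

\Step1 \emph{Two times.} For $\alpha>0$,
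\[
\mathcal R:=\int_0^\infty e^{-\alpha t}\,\E[F(\Xi_0)F(\Xi_t)]\,dt=\sup_f\Big(2\E[F(\Xi)f]-\alpha\E f^2-\cE(f)\Big).
\]
The maximizer satisfies $|f|\le1/\alpha$ and $\cE(f)\le1/\alpha$. The same formula holds for the quantities $\mathcal R^\pm$ attached to $X^\pm$. There the supremum may be restricted, by density and truncation, to cylinder functions with $|g|\le2/\alpha$ and $\cE^\pm(g)\le4/\alpha$.

Let $f$ be the maximizer for $\mathcal R$ and $g=\E[f|X]$. Then $\E[F(X)g]=\E[F(\Xi)f]+o(1)$ and $\E g^2\le\E f^2$. Proposition \ref{Pr:low} gives $\mathcal R\le\mathcal R^-+o(1)$. Conversely, take an almost maximizer $g$ for $\mathcal R^+$ and $f=\E[g|\sigma]$. Proposition \ref{Pr:up} gives in the same way $\mathcal R^+\le\mathcal R+o(1)$. Since $\mathcal R^+$ and $\mathcal R^-$ have the same limit, $\mathcal R$ also converges to it.

These quantities are Stieltjes transforms of spectral measures with mass at most $1$. The measures thus have the same vague limit. Integrating the exponential function against them and polarizing, we get
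\begin{equation}\label{two}
\E[F(\Xi_0)G(\Xi_t)]\to\E[F(X^\infty(0))G(X^\infty(t))]
\end{equation}
for all observables $F,G$ and all $t\ge0$.

\Step2 \emph{Several times.} Let $P_t$ and $P_t^+$ be the semigroups of $\sigma$ and $X^+$, and let $F_t(x)=\E[F(X^\infty(t))|X^\infty(0)=x]$. In the coupling of Proposition \ref{Pr:diff}, we condition on all the initial data. This shows that $P_t^+F(X^+(0))\to F_t(X^\infty(0))$ in $L^2$. By the symmetry of $P_t^+$,
\[
\nu_A(F_t^2)=\lim\E[F(X^+(0))F(X^+(2t))]=\E[F(X^\infty(0))F(X^\infty(2t))].
\]
Expanding the square and using \eqref{two}, we deduce that for every observable $G$
\begin{equation}\label{strong}
\lim\|P_t(F\circ\Xi)-G\circ\Xi\|_{L^2(\mu_N)}=\lim\|P_t^+F-G\|_{L^2(\pi_N)}=\|F_t-G\|_{L^2(\nu_A)}.
\end{equation}
The right-hand side can be made arbitrarily small by the choice of $G$.

Consider the expectation of a product of observables at times $t_1<\dots<t_k$, for $\Xi$ or for $X^+$. By the Markov property and \eqref{strong}, the last factor can be replaced by the same observable $G$ at time $t_{k-1}$ for both processes, with an arbitrarily small error in the limit. By induction on $k$, the two expectations have the same limit. So the finite-dimensional distributions of $\Xi$ converge to those of $X^\infty$. The same argument shows that $X^\infty$ is a Markov process with transition operators $F\mapsto F_t$.

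\Step3 \emph{Tightness.} Let $\phi$ be smooth. By reversibility,
\[
\langle\Xi_t-\Xi_0,\phi\rangle=\tfrac12\mathcal M_t-\tfrac12(\mathcal M'_T-\mathcal M'_{(T-t)-}),
\]
where $\mathcal M$ and $\mathcal M'$ are the Dynkin martingales of $\langle\Xi,\phi\rangle$ for the process and for its time reversal. Their jumps are $O(\delta^3/N)$. Their predictable brackets grow at a rate $O(\Theta N^3\delta^6N^{-2})=O(1)$. They are therefore tight, with continuous limit points, and so is $\langle\Xi_\cdot,\phi\rangle$. By Mitoma's theorem \cite{Mi}, $\Xi$ is tight in $D([0,T];\mathcal D'(\T))$. Theorem \ref{Th:main} is proved.\hfill$\Box$

\section{Initial laws out of equilibrium}

The strong convergence \eqref{strong} allows us to leave the stationary regime. For instance, we may condition $\mu_N$ on an event whose probability stays bounded below, such as an interval of values for the rescaled total magnetization.

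\begin{Th}\label{Th:noneq}
Let $\beta_N$ be as in Theorem \ref{Th:main}. Assume that $\sigma(0)$ has law $\varrho_N\mu_N$, that
\[
\varepsilon(R):=\sup_N\mu_N(\varrho_N\mathbf 1_{\varrho_N>R})\to0\qquad\text{as }R\to\infty,
\]
and that $\Xi(\sigma(0))$ converges in law to a measure $\nu$. Then the solution of \eqref{SCH} with initial law $\nu$ is global, and $\Xi(\sigma(\cdot))$ converges in law to it in $D([0,T];\mathcal D'(\T))$ for every $T>0$.
\end{Th}

\begin{proof}
For every observable $F\ge0$ we have $\nu(F)\le R\,\nu_A(F)+\varepsilon(R)$. Hence $\nu=\varrho\,\nu_A$ for some density $\varrho$, and the solution is global by Theorem \ref{Th:main}. The law of the path $\sigma(\cdot)$ has density $\varrho_N(\sigma(0))$ with respect to the stationary one, so tightness is preserved.

We repeat the induction of Step 2 in Section \ref{S26}. Replacing the last factor $F(\Xi_{t_k})$ by $G(\Xi_{t_{k-1}})$ now costs at most
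\[
R\,\|P_{t_k-t_{k-1}}(F\circ\Xi)-G\circ\Xi\|_{L^2(\mu_N)}+2\varepsilon(R).
\]
By the Markov property of $X^\infty$, the same replacement for the limit process costs at most
\[
R\,\|F_{t_k-t_{k-1}}-G\|_{L^2(\nu_A)}+2\nu_A(\varrho\mathbf 1_{\varrho>R}).
\]
We choose $R$ large, then $G$ by \eqref{strong}. The induction ends at time $0$, where the convergence is assumed.
\end{proof}

\end{document}
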